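\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage[headings]{fullpage}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\VV}{\mathbb V}
\newcommand{\OO}{\mathcal O}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
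\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Beilinson's conjecture on vertical cycles for powers of CM elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety over a number field. A conjecture of Beilinson predicts that every cycle on a good reduction of $X$ is, up to torsion, the boundary of a higher Chow cycle on $X$ whose boundary vanishes at all other good primes. We prove this in every codimension for all powers of an elliptic curve over $\QQ$ with complex multiplication, and for their base changes to ring class fields. The case of a square is due to Mildenhall. We deduce the conjecture for the Fermat cubic and quartic hypersurfaces of every dimension. We also obtain, at primes $\ell$ that split in the CM field, the surjectivity of the $\ell$-adic regulator on $\CH^{i+1}(E^m,1)$ predicted by Bloch and Kato. The proof shows that a generating series of vertical cycles is modular, and then that the growth of its coefficients at a supersingular prime forces it to vanish.
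\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This article takes up, in arbitrary codimension, a question that Mildenhall \cite{Mi} and Flach \cite{Fl} answered for the square of an elliptic curve. Let $X$ be a smooth projective variety over a number field $F$, with a smooth projective model $\mc X$ over a non-empty open subset of $\Spec\OO_F$. With rational coefficients, there is a localisation sequence \cite{Le}
\begin{equation}\label{eq:loc}
\CH^{i+1}(X,1)\xrightarrow{\ \partial\ }\bigoplus_{\mathfrak p}\CH^i(\mc X_{\mathfrak p})\longrightarrow\CH^{i+1}(\mc X)\longrightarrow\CH^{i+1}(X)\longrightarrow0,
\end{equation}
and Beilinson's conjectures \cite{Be} predict that $\partial$ is surjective. Equivalently, every cycle on $\mc X$ supported in closed fibres should be torsion. For $i=0$, this follows from the finiteness of class groups. For $i=1$, it was proved by Mildenhall and Flach when $X$ is the square of a modular elliptic curve over $\QQ$, and later for some other surfaces, such as the Fermat quartic (Otsubo \cite{Ot}). Weston \cite{We} extended Flach's construction to the adjoint motives of modular forms of higher weight. There is also a weaker, local problem, in which the boundary is prescribed at one prime and left uncontrolled at the others; see Spie{\ss} \cite{Sp2} and Sreekantan \cite{Sr1}. Now let $X=E^m$, where $E$ has complex multiplication (CM) by $K$ and Hecke character $\psi$. The even cohomology of $X$ is built from Tate twists of the characters $(\psi/\ol\psi)^c$ with $|c|\le m/2$, and all of these become algebraic at a supersingular prime. Products of Mildenhall's elements with algebraic cycles reach only $|c|\le1$, so they leave the conjecture open already for $E^4$. We prove that $\partial$ is surjective for every CM elliptic curve $E/\QQ$, every $m$ and every $i$. More generally, we prove this for every variety whose motive is built from $E$ over a ring class field of $K$ (Theorem~\ref{thm:main}). This includes the Fermat cubics and quartics of all dimensions.

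We fix notation in Section~\ref{sec:notation}. In Section~\ref{sec:hecke}, we construct rational equivalences between Hecke correspondences by counting maps from an elliptic curve to a plane cubic. The maps are compactified as quasimaps \cite{CKM}, and incidence conditions are imposed as in Lian's work \cite{Li}. The use of such equivalences to produce higher Chow cycles goes back to Mellit \cite{Me}; see also \cite{Sr2}. Du \cite{Du} has recently proved a closely related statement, the modularity of Heegner cycles in the Chow groups of Kuga--Sato varieties, also by means of isogeny correspondences. We claim no priority for results of this type, and give a full proof of the one we need. Section~\ref{sec:series} deduces that a generating series of vertical cycles over a ring of integers is a cusp form. The main argument is in Section~\ref{sec:CM}. Dividing by theta series, as in \cite{YZZ}, we extract a weighted analogue of the series of zero-cycles of Kudla--Rapoport--Yang \cite{KRY}. Its behaviour at split primes forces it to be a combination of CM forms. At a supersingular prime $p$, however, its coefficients involve the precision to which an endomorphism $p^rx$ can be lifted, and this is unbounded in $r$. CM forms cannot grow in this way, so the cycles vanish. Section~\ref{sec:main} contains the main theorem and its application to $\ell$-adic regulators.

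\section{Notation and conventions}\label{sec:notation}

\subsection{Chow groups and vertical classes}
Cycles and Chow groups have rational coefficients, and a subscript $\CC$ denotes extension of scalars. We use the intersection theory of \cite{Fu}, including its extension to schemes of finite type over $\ZZ$ in \cite[Chapter~20]{Fu}. Number fields are subfields of $\ol\QQ\subset\CC$, and $G_F=\Gal(\ol\QQ/F)$. Unless another field is specified, a \emph{place} is a finite place of $\ol\QQ$. Tate twists are omitted from geometric cohomology when they play no role.

Let $\mc X$ be smooth and projective over an open subset of $\Spec\OO_L$, with generic fibre $X$. A place $v$ above this subset determines a geometric fibre $X_v$. Let $\kappa_0$ be the residue field of $L$ at $v$. A class $z\in\CH^i(X_v)$ is defined over a finite extension $\kappa$ of $\kappa_0$, and we write
\[ [z]_v\in\CH^{i+1}(\mc X) \]
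for its push-forward divided by $[\kappa:\kappa_0]$. Linear combinations of such classes are called \emph{vertical}. They form the kernel of $\CH^{i+1}(\mc X)\to\CH^{i+1}(X)$. The operation $z\mapsto[z]_v$ commutes with flat pull-back, proper push-forward, and multiplication by classes on $\mc X$. It therefore commutes with correspondences between smooth projective models.

\begin{theorem}[Spie{\ss} \cite{Sp1}, Kahn \cite{Kah}]\label{thm:finite}
Let $A$ be a product of elliptic curves over $\ol\FF_p$ and let $\ell\neq p$. The cycle class map identifies $\CH^*(A)\otimes\QQ_\ell$ with the algebra of Tate classes of $A$, and this algebra is generated by divisors.
\end{theorem}

\subsection{Symmetric powers}
Let $k\ge1$. Given elliptic curves $E$ and $E'$ over a scheme $T$, put $W_T=(E\times_TE')^k$, with coordinates $z_i\in E$ and $z_i'\in E'$. The group of signed permutation matrices acts on each of $E^k$ and $E'^k$. Let $\eps$ be the product of the two idempotents attached to the determinant character. As in \cite{Sc}, on the cohomology of a geometric fibre $\eps$ is the projection onto
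\[ \VV=\Sym^kH^1(E)\otimes\Sym^kH^1(E'), \]
which lies in degree $2k$. As a representation of $\SL_2\times\SL_2$, the space $\VV$ occurs exactly once in this cohomology. A non-singular integer matrix $M$ acting on $E^k$ acts on $\VV$ through its top exterior power, so on cohomology
\begin{equation}\label{eq:det}
\eps M_*=\det(M)\,\eps.
\end{equation}
If $\vp:E\to E'$ is an isogeny with graph $\Gamma_\vp$, we put $\gamma(\vp)=\eps\cl(\Gamma_\vp^k)\in\VV$. As a correspondence this is $\Sym^k\vp^*$. In particular it is non-zero.

\subsection{Complex multiplication}\label{sec:cmnotation}
Let $K$ be an imaginary quadratic field, with discriminant $d_K$ and different $\mathfrak d$. Let $\Omega$ be the union of its ring class fields. This is the subfield of $K^{\rm ab}$ fixed by the finite ideles of $\QQ$.

Let $E/\ol\QQ$ have CM by $K$. We use the main theorem of complex multiplication in the following form \cite[Theorem~5.4]{Sh}. Suppose that $\sigma\in G_K$ and that a finite idele $a$ of $K$ maps to $\sigma|_{K^{\rm ab}}$ under the suitably normalised reciprocity map. Then there is a $K$-linear quasi-isogeny $\beta:E^\sigma\to E$ such that $\beta\circ\sigma$ is multiplication by $a$ on the rational adelic Tate module of $E$.

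\begin{hypothesis}\label{hyp}
The curve $E$ is defined over $\Omega$, and $G_\Omega$ acts on its torsion points through scalars in $\widehat\ZZ^\times$.
\end{hypothesis}

This condition is invariant under isogenies over $\Omega$.

\begin{lemma}\label{lem:hyp}
Hypothesis~\ref{hyp} holds if $E$ is defined over $\QQ$. If $\OO_K^\times=\{\pm1\}$, it holds for every $E/\Omega$ with CM by $K$.
\end{lemma}
\begin{proof}
For $\sigma\in G_\Omega$ we may take $a\in\widehat\ZZ^\times$. Then $\sigma$ acts as $\beta^{-1}a$ with $\beta\in K^\times$. Since $\sigma$ preserves a lattice, $\beta$ is a unit, which gives the second assertion. If $E$ is defined over $\QQ$, its torsion points are defined over $K^{\rm ab}$. Complex conjugation commutes with $\sigma$ on $K^{\rm ab}$, because $\ol a=a$, and it acts $K$-antilinearly on the Tate module. Hence $\beta=\ol\beta$.
\end{proof}

\subsection{Modular forms}
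The Hecke operator $T_j$ on $S_{k+2}(\Gamma_1(3))$ is defined by the correspondence that sends a pair $(E,P)$ to its quotients by the subgroups of order $j$ not containing $P$. We have $a_1(T_jf)=a_j(f)$ for all $j\ge1$. The ring of modular forms on $\Gamma_1(3)$ is a polynomial ring on generators of weights $1$ and $3$, and its ideal of cusp forms is generated by one form of weight $6$. Thus, for $k\ge1$,
\begin{equation}\label{eq:dim}
\dim S_{k+2}(\Gamma_1(3))=\lceil k/3\rceil-1.
\end{equation}

\section{Rational equivalences between Hecke correspondences}\label{sec:hecke}
We fix $k\ge1$ in this section and the next. We construct one relation among Hecke correspondences for each integer $n\ge k/3$. By \eqref{eq:dim}, these relations will turn out to characterise cusp forms.

\subsection{Cycles lying over divisors}
Let $\mc U=\Spec\ZZ[a_1,a_2,a_3,a_4,a_6,\Delta^{-1}]$ be the space of Weierstrass equations. The scheme $B=\mc U\times\mc U$ carries two elliptic curves $E$ and $E'$. Let $\wt B\to B_\QQ$ be the finite \'etale cover parametrising points $P\in E$ and $P'\in E'$ of order $3$.

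\begin{definition}
Let $T$ be $B$, $B_\QQ$ or $\wt B$. A cycle $\xi$ of codimension $k+1$ on $W_T$ is \emph{degenerate} if none of its components dominates $T$. Let $D\subset T$ be a prime divisor. The components of $\xi$ with image $D$ define a cycle of codimension $k$ on the geometric generic fibre of $W_D$. The image of its cohomology class under $\eps$ is the \emph{symbol} of $\xi$ at $D$.
\end{definition}

In characteristic zero, symbols may be computed in rational Betti cohomology. Linear relations between them are therefore independent of the prime $\ell$ used.

Let $\wt H_j\to\wt B$ be the finite unramified scheme of isogenies $\vp:E\to E'$ of degree $j$ with $\vp(P)=P'$. Let $\wt{\mc T}_j$ be the push-forward to $W_{\wt B}$ of the universal $\Gamma_\vp^k$ over $\wt H_j$. The cyclic isogenies form a geometrically irreducible component of $\wt H_j$, because $\Gamma_1(3)$ acts transitively on the cyclic subgroups of order $j$ not containing $P$. Its image is a prime divisor $C_j\subset\wt B$. At the geometric generic point of $C_j$, the group $\Hom(E,E')$ is infinite cyclic, and exactly one of its generators, say $\vp_j$, sends $P$ to $P'$. Hence the $C_j$ are distinct, and each is birational to the corresponding component of $\wt H_j$. The image of $\wt H_j$ is contained in the union of the $C_{j/a^2}$ with $a^2\mid j$.

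\begin{lemma}\label{lem:symbols}
A degenerate cycle lying over $C_1\cup\dots\cup C_n$ has the same symbols as $\sum_{j\le n}c_j\wt{\mc T}_j$ for unique $c_j\in\QQ$. Its symbol at $C_n$ is $c_n\gamma(\vp_n)$.
\end{lemma}
\begin{proof}
The symbol at $C_j$ is invariant under the monodromy of a dense open subset of $C_j$. If we identify $H^1(E)$ and $H^1(E')$ by $\vp_j$, this monodromy is a subgroup of finite index in $\SL_2(\ZZ)$ acting diagonally. Its invariants in $\VV$ form the line spanned by $\gamma(\vp_j)$. The cycle $\wt{\mc T}_j$ has symbol $\gamma(\vp_j)$ at $C_j$ and lies over $C_1\cup\dots\cup C_j$. The lemma follows by triangularity.
\end{proof}

\subsection{Maps to a plane cubic}

\begin{proposition}\label{prop:relation}
Let $n\ge k/3$ be an integer. There is a degenerate cycle $R_n$ on $W_{\wt B}$ which is rationally equivalent to zero and has the same symbols as $\sum_{j\le n}c_{n,j}\wt{\mc T}_j$, where $c_{n,j}\in\QQ$ and $c_{n,n}\ne0$.
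\end{proposition}
\begin{proof}
All products are taken over $\wt B$, and $\pi$ denotes the structure maps to $\wt B$. Let $G=\ZZ/3\ZZ$ act on $E$ and $E'$ through translation by $P$ and $P'$, and let $\varpi:E\to\ol E$ and $\varpi':E'\to\ol E{}'$ be the quotients. Put
\[ \mc L=\varpi^*\OO(n\cdot0),\qquad\mc M=\varpi'^*\OO(0),\qquad\mc V=(\pi_*\mc M)^\vee, \]
with their natural $G$-actions. Note that $[-1]^*\mc M\cong\mc M$. Sending $z'$ to the line $\mc M_{z'}^{-1}\subset\mc V$ embeds $E'$ equivariantly in the bundle of planes $\PP(\mc V)$. The image is defined by a $G$-invariant cubic form $\Phi$ on $\mc V$ with values in a $G$-equivariant line bundle $\mc I$ on $\wt B$.

\emph{Step 1: the space of maps.} The fibres of $\pi_*\mc L$ are sums of $n$ copies of the regular representation of $G$. Hence $(\pi_*\mc L\otimes\mc V)^G$ has rank $3n$. Let $\PP$ be its bundle of lines. It carries a tautological $G$-invariant section $s$ of $\OO_\PP(1)\otimes\mc L\otimes\mc V$. The bundle $\mc L^3\otimes\mc I$ descends to a line bundle $\mc N$ on $\ol E$, which on each fibre differs from $\OO(3n\cdot0)$ by a $3$-torsion class. We view $\Phi(s)$ as a section of $\OO_\PP(3)\otimes\mc N$.

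Let $U\subset E^k$ be the open set on which $9(z_i-z_j)\ne0$ for $i\neq j$ and $9\sum z_i\ne0$. Over $U$ the points $\varpi(z_i)$ are distinct. The bundle $\mc N(-\sum\varpi(z_i))$ has degree $3n-k\ge0$, and it is non-trivial on each fibre when this degree is zero. Its direct image is therefore a vector bundle $\mc B$ of rank $3n-k$ on $U$, whose formation commutes with base change.

Put $Y_0=\PP\times U\times E'^k$. The value $s(z_i)$ defines a section of the rank two bundle
\[ \mc Q_i=\OO_\PP(1)\otimes\mc L_{z_i}\otimes(\mc V/\mc M_{z_i'}^{-1}). \]
Let $Y_1\subset Y_0$ be the common zero scheme of these $k$ sections. On $Y_1$, the section $\Phi(s)$ vanishes along every $\varpi(z_i)$, so it defines a section of $\OO_\PP(3)\otimes\mc B$. Let $Y_2\subset Y_1$ be its zero scheme. Taking localised top Chern classes twice \cite[\S14.1]{Fu}, we obtain a cycle supported on $Y_2$ whose class on $Y_0$ is
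\begin{equation}\label{eq:chern}
c_{3n-k}(\OO_\PP(3)\otimes\mc B)\prod_{i=1}^kc_2(\mc Q_i).
\end{equation}
Push this cycle forward to $U\times E'^k$, and let $\rho$ be its closure in $W_{\wt B}$. Its codimension is $(3n+k)-(3n-1)=k+1$.

\emph{Step 2: the support and the leading symbol.} At a geometric point of $Y_2$ we have $\Phi(s)=0$. After removing its base points, $s$ therefore defines a $G$-equivariant morphism $f:E\to E'$ of degree at most $n$. The degree equals $n$ exactly when $s$ has no base points. Write $f=\vp+t$ with $\vp$ a homomorphism. Equivariance says that $\vp(P)=P'$, so $\vp$ is an isogeny. Thus $\rho$ is degenerate and lies over $C_1\cup\dots\cup C_n$.

Over the geometric generic point of $C_n$ we must have $\vp=\vp_n$. There are then no base points, and $z_i'=f(z_i)$. The possible $[s]\in\PP$ correspond to the points $t\in E'$ for which $(\vp_n+t)^*\mc M\cong\mc L$ equivariantly. The map $E'\to\Pic^n(\ol E)$ sending $t$ to the descent of $(\vp_n+t)^*\mc M$ is a translate of an isogeny, so these $t$ form a finite non-empty set. Hence $Y_2$ has the expected codimension $3n+k$ over the generic point of $C_n$. Its local equations form a regular sequence there, and the localised class is its fundamental class. So $\rho$ is there a positive combination of translates of $\Gamma_{\vp_n}^k$, and its symbol at $C_n$ is non-zero.

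\emph{Step 3: removing the class of $\rho$.} Let $\iota$ be the involution $z_1'\mapsto-z_1'$. Since $\mc M$ is symmetric, $\iota$ fixes the class \eqref{eq:chern}. Hence $(1-\iota_*)\rho$ is rationally equivalent to a cycle $\rho'$ supported on $(E^k\smallsetminus U)\times E'^k$. Let $r$ be the endomorphism of $E^k$ given by $r(z)_i=kz_i-2\sum_jz_j$, and put
\[ \Theta=([k]_*-r_*)\circ\sum_{g\in\mathfrak S_k}\sgn(g)g_*\circ[9]_*, \]
where all maps act on $E^k$ only. Each component of $[9]_*\rho'$ lies in a diagonal $z_i=z_j$ or in the locus $\sum z_i=0$. A component of the first kind is fixed by a transposition, so the alternating sum kills it. The locus $\sum z_i=0$ is stable under $\mathfrak S_k$, and $r$ agrees with $[k]$ on it. Thus $\Theta\rho'=0$, and
\[ R_n=\Theta(1-\iota_*)\rho \]
is rationally equivalent to zero. It lies over $C_1\cup\dots\cup C_n$. Since $\det r=-k^k$, formula \eqref{eq:det} shows that its symbols are those of $\rho$ multiplied by $4k^k\,k!\,9^k$. We conclude by Lemma~\ref{lem:symbols}.
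\end{proof}

\subsection{Comparison with cusp forms}
We have not computed the $c_{n,j}$ with $j<n$, which come from sections with base points. The next result makes this unnecessary.

\begin{proposition}\label{prop:cusp}
A sequence $(b_j)_{j\ge1}$ of complex numbers satisfies $\sum_{j\le n}c_{n,j}b_j=0$ for all $n\ge k/3$ if and only if $\sum b_jq^j\in S_{k+2}(\Gamma_1(3))$.
\end{proposition}
\begin{proof}
We work with Betti cohomology over $\CC$. The Leray spectral sequence gives $\eps H^{2k+2}(W_{\wt B})=H^2(\wt B,\VV)$, and similarly with supports over a divisor $D$. By purity, an element of $H^2_D(\wt B,\VV)$ is determined by a section of $\VV$ on a dense open subset of $D$. For the class of a degenerate cycle, this section is given by its symbols. As $R_n$ has class zero, it follows that
\[ \sum_jc_{n,j}\,\eps\cl(\wt{\mc T}_j)=0\quad\text{in }H^2(\wt B,\VV). \]
Choose a Weierstrass equation for the universal curve over the modular curve $Y(3)$, and pull back along the resulting map $Y(3)\times Y(3)\to\wt B$. This map is transverse to $\wt H_j$, since $\wt H_j$ comes from the moduli stack of quadruples $(E,P,E',P')$, over which $\wt B$ is smooth and $Y(3)^2$ is \'etale.

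The pull-back of $\eps\cl(\wt{\mc T}_j)$ defines a map $H^1_c(Y(3),\Sym^k)\to H^1(Y(3),\Sym^k)$. It sends a compactly supported lift of the Eichler--Shimura class of $f\in S_{k+2}(\Gamma_1(3))$ to the class of $T_jf$, up to a non-zero constant independent of $j$. The Eichler--Shimura map is injective, so $\sum c_{n,j}T_jf=0$. Taking first coefficients gives $\sum c_{n,j}a_j(f)=0$.

Thus all cusp forms satisfy the relations. Since $c_{n,n}\ne0$, a solution is determined by the $b_j$ with $j<k/3$. The space of solutions therefore has dimension at most $\lceil k/3\rceil-1$, and \eqref{eq:dim} finishes the proof.
\end{proof}

\section{A generating series of vertical classes}\label{sec:series}
Let $L$ be a number field and $S=\Spec\OO_L$. Let $\eta:S\to B$ be a morphism, giving two elliptic curves $E_1$ and $E_2$ over $S$. We assume that all homomorphisms between their geometric generic fibres are defined over $L$. We now pull back the relations of Section~\ref{sec:hecke} along $\eta$. As $B$ is smooth over $\ZZ$, there are refined Gysin maps $\eta^!$, compatible with proper push-forward and flat pull-back. They lower dimensions by $\dim B-1$.

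\begin{lemma}\label{lem:pullback}
Let $\xi$ be a degenerate cycle on $W_B$ whose symbols vanish at all prime divisors of characteristic zero. Then $\eps\eta^!\xi=0$ in $\CH^{k+1}(W_S)$.
\end{lemma}
\begin{proof}
The remaining prime divisors are the fibres $B_{\FF_p}$. By Igusa's theorem, the geometric $\ell$-adic monodromy of $(E,E')$ over such a fibre is $\SL_2(\ZZ_\ell)^2$ for $\ell\neq p$. This group has no invariants in $\VV$, so all symbols of $\xi$ vanish.

We may assume that all components of $\xi$ have the same image $D\subset B$. Choose a projective birational map $D'\to D$, with $D'$ integral, over which their strict transforms are flat. Then $\xi$ is the push-forward of a cycle $\xi'$ on $W_{D'}$ with flat components, and $\eta^!\xi'$ is obtained from $\eta^![D']$ by flat pull-back to these components.

If $D$ has codimension at least two, then $\eta^![D']=0$ for dimension reasons. If $D$ is a divisor, $\eta^![D']$ is represented by a combination of closed points $d$. So $\eta^!\xi$ is a combination of push-forwards of the fibres $\xi'_d$, which are cycles on products of elliptic curves over finite fields. By flatness, $\eps\cl(\xi'_d)$ is the specialisation of the symbol at $D$, so it is zero. Theorem~\ref{thm:finite} shows that $\eps\xi_d'$ is rationally equivalent to zero.
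\end{proof}

Let $v$ be a place, and let $(\OO_v,\mathfrak m_v)$ be the strict henselisation of $\OO_L$ at $v$. For $\vp\in\Hom(E_{1,v},E_{2,v})$, put
\[ \nu_v(\vp)=\sup\{a\ge1:\vp\text{ lifts to }\OO_v/\mathfrak m_v^a\}. \]
From now on, $\sum_v$ runs over one place above each finite place of $L$. Define
\[ Z_j=\sum_v\ \sum_{\substack{\deg\vp=j\\ \nu_v(\vp)<\infty}}\nu_v(\vp)\,[\eps\Gamma_\vp^k]_v\in\CH^{k+1}(W_S). \]

\begin{theorem}\label{thm:modular}
The sum defining $Z_j$ is finite. For every linear map $\lambda:\CH^{k+1}(W_S)\to\CC$,
\[ \sum_{3\nmid j}\lambda(Z_j)q^j\in S_{k+2}(\Gamma_1(9)). \]
\end{theorem}
\begin{proof}
Let $\mc T_j$ be the closure in $W_B$ of the push-forward of $\wt{\mc T}_j$ to $W_{B_\QQ}$. The closure of the push-forward of $R_n$ is rationally equivalent to a cycle lying over finitely many fibres $B_{\FF_p}$. Hence $\sum_jc_{n,j}\mc T_j$ is rationally equivalent to a cycle to which Lemma~\ref{lem:pullback} applies. By Proposition~\ref{prop:cusp},
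\[ \sum_j\lambda(\eps\eta^!\mc T_j)q^j\in S_{k+2}(\Gamma_1(3)). \]
Deleting the terms with $3\mid j$ gives a cusp form on $\Gamma_1(9)$. It remains to show that $\eps\eta^!\mc T_j=8Z_j$ for $3\nmid j$.

Let $H_j\to B$ be the finite unramified scheme of isogenies $E\to E'$ of degree $j$. It is a torsor, under the smooth group of changes of Weierstrass coordinates, over the scheme of subgroups of order $j$ of $E/\mc U$. The latter is finite and flat over $\mc U$ by \cite[Theorem~6.8.1]{KM}. So $H_j$ is flat over $\ZZ$ and Cohen--Macaulay of pure dimension $\dim B-1$. If $3\nmid j$, then $\wt H_j\to H_{j,\QQ}$ is finite \'etale of degree $8$. Thus $\mc T_j$ is $8$ times the push-forward of the universal $\Gamma_\vp^k$ over $H_j$.

The scheme $S\times_BH_j$ is finite and unramified over $S$. It is the disjoint union of copies of $S$, one for each isogeny of degree $j$ over $L$, and an Artinian scheme. Over $\OO_v$, the Artinian part is the disjoint union of the $\Spec\OO_v/\mathfrak m_v^{\nu_v(\vp)}$ with $\nu_v(\vp)<\infty$. This proves the finiteness. On each copy of $S$, the class $\eta^![H_j]$ lies in $\Pic(S)\otimes\QQ=0$. On the Artinian part the intersection is proper, and the multiplicities are the lengths because $H_j$ is Cohen--Macaulay \cite[Proposition~7.1]{Fu}. Flat pull-back to the universal graph gives the required formula.
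\end{proof}

\section{Curves with complex multiplication}\label{sec:CM}
In this section, $F$ is a number field with $K\subset F\subset\Omega$, and $E/F$ is an elliptic curve with $\End(E)=\OO_K$ that satisfies Hypothesis~\ref{hyp}. Let $L/F$ be a finite Galois extension over which $E$ has good reduction everywhere, and let $\mc E/\OO_L$ be the N\'eron model. The group $\Gal(L/F)$ acts on $\CH^*(\mc E^m)$, and $\sigma[z]_v=[\sigma z]_{\sigma v}$ for $\sigma\in G_F$. We prove the following.

\begin{theorem}\label{thm:vanishing}
For every $m$, every vertical class in $\CH^*(\mc E^m)$ that is invariant under $\Gal(L/F)$ is zero.
\end{theorem}

Write $\Tr$ for the sum over $\Gal(L/F)$. We must show that $\Tr[z]_v=0$ for all $v$ and $z$. For a given pair $(v,z)$ we are free to enlarge $L$, because the class $\Tr[z]_v$ formed over a larger field pushes forward to a positive multiple of the one formed over $L$.

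\subsection{The basic classes}
Let $V_v$ be the space of $K$-antilinear elements of $\End(E_v)\otimes\QQ$, and let $p$ be the prime below $v$. By Deuring's theory, $V_v=0$ if $p$ splits in $K$. Otherwise $V_v$ is a $K$-line, and $\End(E_v)$ is a maximal order in the quaternion algebra ramified at $p$ and $\infty$. Each endomorphism of $E_v$ is uniquely a sum $y+x$ with $y\in\mathfrak d^{-1}$ and $x\in V_v$, and
\[ \deg(y+x)=\deg y+\deg x,\qquad x^2=-\deg x. \]

Using Theorem~\ref{thm:finite} and an isomorphism $\CC\cong\ol\QQ_\ell$, we compute in $\CH^*(E_v^m)_\CC$ by means of cohomology. Choose a basis $h_+,h_-$ of $H^1(E_v)$ on which $\alpha\in\OO_K$ acts by $\alpha$ and $\ol\alpha$. Fix an $\alpha$ for which $1,\alpha,\ol\alpha,\alpha\ol\alpha$ are distinct. There are then complex polynomials $e_\pm$ in $\alpha^*$ that act on the cohomology of every fibre as the projections onto the lines spanned by $h_\pm$. Applying $e_+\otimes e_-$ and $e_-\otimes e_+$ to the diagonal gives Galois-invariant classes $\delta,\ol\delta\in\CH^1(\mc E^2)_\CC$. On each fibre they are non-zero multiples of $h_+\otimes h_-$ and $h_-\otimes h_+$. Since a non-zero $x\in V_v$ interchanges the two eigenlines, we have
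\begin{equation}\label{eq:graph}
(e_+\otimes e_-)\Gamma_{y+x}=y\,\delta,\qquad(e_+\otimes e_+)\Gamma_{y+x}=\langle x\rangle.
\end{equation}
Here $\langle x\rangle$ is a multiple of $h_+\otimes h_+$ which is non-zero for $x\ne0$, and $\langle\alpha x\rangle=\ol\alpha\langle x\rangle$ for all $\alpha\in K$. For $c\ge1$, put
\[ x^{[c]}=\langle x\rangle\times\dots\times\langle x\rangle\in\CH^c(E_v^{2c})_\CC. \]

\begin{lemma}\label{lem:reduction}
To prove Theorem~\ref{thm:vanishing}, it suffices to show that for each $c\ge1$ and each $v$ with $V_v\ne0$, there is a non-zero $x\in V_v$ with $\Tr[x^{[c]}]_v=0$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:finite}, $\CH^*(E_v^m)_\CC$ is spanned by products of pull-backs of the origin, of $\delta$, of the $\langle x\rangle$, and of their complex conjugates. In cohomology, a non-zero product is a pure tensor in $1$, $h_+$, $h_-$ and the class of a point. Pair off the factors $h_+$ and $h_-$ as far as possible. Up to a scalar and complex conjugation, the product then takes the form $w\cdot{\rm pr}^*x^{[c]}$. Here ${\rm pr}$ is a projection $E^m\to E^{2c}$ with $c\geq 0$, we set $x^{[0]}=1$, and $w$ is a product of pull-backs of $\delta$ and the origin. As $w$ is a Galois-invariant class on $\mc E^m$,
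\[ \Tr[w\cdot{\rm pr}^*x^{[c]}]_v=w\cdot{\rm pr}^*\Tr[x^{[c]}]_v. \]
For $c=0$ this vanishes because the class group of $L$ is finite. For $c\geq1$, all non-zero $x$ give proportional classes.
\end{proof}

\subsection{Separating the places above $p$}
If $v$ lies above $p$, then $\End(E_v)$ acts on the prime-to-$p$ torsion of $E(\ol\QQ)$ through reduction at $v$. The next lemma shows that the action of an antilinear endomorphism determines $v$ up to conjugacy over $F$. It is the only point at which we use Hypothesis~\ref{hyp} and the inclusion $F\subset\Omega$.

\begin{lemma}\label{lem:separate}
Let $v$ lie above $p$, and let $x_0\in V_v\cap\End(E_v)$ be non-zero. For every sufficiently divisible $N$ prime to $p$, the following holds. Suppose that $v'$ lies above $p$, and that $x\in V_{v'}\cap\End(E_{v'})$ has the same degree as $x_0$ and agrees with $x_0$ on $E[N]$. Then $(v',x)=\sigma(v,x_0)$ for some $\sigma\in G_F$.
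\end{lemma}
\begin{proof}
The pairs $(v',x)$ above $p$ with $\deg x=\deg x_0$ form finitely many $G_F$-orbits. For a given pair, the set of $\sigma\in G_F$ with $\sigma x\sigma^{-1}=x_0$ on $E[N]$ is compact. We may therefore assume that $x$ and $x_0$ agree on all prime-to-$p$ torsion points.

Since $p$ does not split in $K$, there is $\sigma\in G_K$ with $\sigma v=v'$. Choose $a$ and $\beta$ as in \S\ref{sec:cmnotation}. Transporting $x_0$ by $\sigma$ and then by $\beta$ gives an element $x_1\in V_{v'}$ of the same degree. It acts on the rational Tate module away from $p$ as $ax_0a^{-1}=(a/\ol a)x_0$. By Hilbert's Theorem 90, $x_1=(\alpha/\ol\alpha)x$ for some $\alpha\in K^\times$. Replacing $(a,\beta)$ by $(\alpha^{-1}a,\alpha^{-1}\beta)$, we may assume that $x_1=x$. Then $a=\ol a$ away from $p$.

The $p$-component of $a$ corresponds under reciprocity to the restriction of an element $\tau$ of the decomposition group of $v$ in $G_K$. So $\sigma'=\sigma\tau^{-1}$ sends $v$ to $v'$ and acts on $K^{\rm ab}$ through an idele of $\QQ$. Thus $\sigma'\in G_\Omega\subset G_F$. By Hypothesis~\ref{hyp}, $\sigma'$ acts on torsion points as a scalar. Hence the transport of $x_0$ by $\sigma'$ agrees with $x$ on the prime-to-$p$ torsion, and so equals $x$.
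\end{proof}

\subsection{Division by theta series}\label{sec:theta}
Fix integers $c,N\ge1$ and a generator $Q$ of $E[N]$ as an $\OO_K$-module. Let $u:E\to E_1$ be the quotient by the cyclic group $\ZZ Q$, which has order $N$. Enlarge $L$ so that it contains $F(E[N])$, and so that the Hodge bundles of $E_1$ and $E$ over $\OO_L$ are trivial. Both curves then have Weierstrass equations with unit discriminant, and Section~\ref{sec:series} applies to $E_1$ and $E_2=E$.

For $y\in\mathfrak d^{-1}$ and $x\in V_v\smallsetminus\{0\}$, put
\[ \omega_v(y,x)=\begin{cases}\nu_v(\vp)&\text{if }y+x=\vp\circ u\text{ with }\vp\in\Hom(E_{1,v},E_v)\text{ and }3\nmid\deg\vp,\\0&\text{otherwise.}\end{cases} \]
This is finite, since $x\ne0$. Elements of $N\OO_K$ factor through $u$ over $\OO_L$. Adding three times such an element to $y$ changes neither $\nu_v(\vp)$ nor $\deg\vp$ modulo $3$. So $\omega_v(y,x)$ depends only on $x$ and the class $\mu$ of $y$ in the finite group $\mathfrak d^{-1}/3N\OO_K$.

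Fix a linear map $\lambda:\CH^{c+1}(\mc E^{2c})_\CC\to\CC$. For $t>0$, define
\[ b_\mu(t)=\sum_v\sum_{\substack{x\in V_v\\\deg x=t}}\omega_v(\mu,x)\,\lambda\big([x^{[c]}]_v\big),\qquad f_\mu=\sum_tb_\mu(t)q^{t/N}. \]
By Theorem~\ref{thm:modular}, the sum defining $b_\mu(t)$ has finitely many non-zero terms. It vanishes unless $d_Kt\in\ZZ$.

\begin{lemma}\label{lem:mero}
Each $f_\mu$ is the expansion of a meromorphic modular form of weight $c+1$ on a congruence subgroup.
\end{lemma}
\begin{proof}
Let $s\ge1$ and $k=c+s$. Define a map $\Pi_s:\CH^{k+1}(W_S)_\CC\to\CH^{c+1}(\mc E^{2c})_\CC$ as follows. Pull back by $u$ on each factor $E_1$. Apply $e_+\otimes e_+$ to the first $c$ pairs of factors and $e_+\otimes e_-$ to the last $s$ pairs. Multiply by $\ol\delta$ on each of the last $s$ pairs, and push forward to the first $c$ pairs.

Let $\vp\circ u=y+x$. Applying $e_+$ to all the source factors commutes with $\eps$, and turns the class of $\Gamma_{y+x}^k$ into a tensor of the form $\pm h_+^{\otimes k}\otimes h^{\otimes k}$ with $h\in H^1(E_v)$. This tensor is fixed by $\eps$. So, by \eqref{eq:graph},
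\[ \Pi_s[\eps\Gamma_\vp^k]_v=(\delta\cdot\ol\delta)^s\,y^s\,[x^{[c]}]_v, \]
where the intersection number $\delta\cdot\ol\delta$ is non-zero and independent of $v$. We have $\deg\vp=(\deg y+\deg x)/N$, and the terms with $x=0$ vanish. Theorem~\ref{thm:modular}, applied to $\lambda\circ\Pi_s$, therefore gives
\begin{equation}\label{eq:system}
\sum_\mu\theta_{s,\mu}f_\mu\in S_{c+s+2}(\Gamma_1(9)),\qquad\text{where }\theta_{s,\mu}=\sum_{y\in\mu}y^sq^{\deg(y)/N}.
\end{equation}
The series $\theta_{s,\mu}$ is one of Hecke's theta series. It is a modular form of weight $s+1$ on a congruence subgroup.

We claim that the columns of the matrix $(\theta_{s,\mu})_{s\ge1,\mu}$ are linearly independent over the field of Laurent series in $q^{1/|d_K|N}$. Suppose that $\sum_\mu\theta_{s,\mu}g_\mu=0$ for all $s$. Taking the coefficient of $q^j$ gives finite sums $\sum_yy^s\xi_y=0$ for all $s\ge1$, where, for $y\in\mu$, the number $\xi_y$ is the coefficient of $q^{j-\deg(y)/N}$ in $g_\mu$. By Vandermonde's determinant, $\xi_y=0$ for $y\ne0$. Every $\mu$ contains a non-zero $y$, and $j$ is arbitrary, so all the $g_\mu$ vanish.

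We can therefore choose finitely many values of $s$ for which \eqref{eq:system} is a square system with non-zero determinant. Cramer's rule expresses $f_\mu$ as a quotient of two modular forms whose weights differ by $c+1$.
\end{proof}

Choose $M$ divisible by $3d_KN$ such that all the $f_\mu$ are modular on $\Gamma(M)$. Let $\mc P$ be the set of primes that split completely in the ray class field $K_M$ of $K$ modulo $M$. These are the primes $\ell=\pi\ol\pi$ with $\pi\equiv1\pmod M$. For such $\ell$, the operator $T_\ell$ in weight $c+1$ acts on the expansion at every cusp of $\Gamma(M)$ by $a(n)\mapsto a(\ell n)+\ell^ca(n/\ell)$.

\begin{lemma}\label{lem:eigen}
For $\ell=\pi\ol\pi\in\mc P$, we have $T_\ell f_\mu=(\pi^c+\ol\pi^c)f_\mu$.
\end{lemma}
\begin{proof}
Suppose that $V_v\ne0$, so that the prime $p$ below $v$ is not $\ell$. Let $V_v^\circ=V_v\cap(\End(E_v)\otimes\ZZ_{(\ell)})$. Then $\omega_v(\mu,\cdot)$ is supported on $V_v^\circ$. We first show that
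\[ \omega_v(\mu,\pi x)=\omega_v(\mu,x)\qquad\text{for }x\in V_v^\circ. \]
The lattice $\Hom(E_{1,v},E_v)\circ u$ is a left ideal of $\End(E_v)$ containing $N$. For $y\in\mu$, it therefore contains $y+x$ if and only if it contains $\pi(y+x)$. Moreover $\pi y\in\mu$, and $\deg\pi$ is prime to $3$. Finally $\nu_v(\pi\vp)=\nu_v(\vp)$ by the Serre--Tate theorem, because $\pi$ is an automorphism of the $p$-divisible group of $\mc E$. The same argument applies to $\ol\pi$.

Identify $\End(E_v)\otimes\ZZ_\ell$ with $M_2(\ZZ_\ell)$ in such a way that $\OO_K\otimes\ZZ_\ell$ is the diagonal subring. Then $V_v^\circ\otimes\ZZ_\ell$ consists of the antidiagonal matrices. So the elements of $V_v^\circ$ of degree divisible by $\ell$ form the set $\pi V_v^\circ\cup\ol\pi V_v^\circ$, and $\pi V_v^\circ\cap\ol\pi V_v^\circ=\ell V_v^\circ$. For $t\in d_K^{-1}\ZZ$, inclusion and exclusion gives
\[ b_\mu(\ell t)=(\pi^c+\ol\pi^c)b_\mu(t)-\ell^cb_\mu(t/\ell).\qedhere \]
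\end{proof}

\begin{proposition}\label{prop:growth}
If $p$ does not split in $K$ and $t$ is fixed, then $b_\mu(p^{2r}t)=O(p^{rc})$ as $r\to\infty$.
\end{proposition}
\begin{proof}
We first show that $f_\mu$ is a cusp form. Let $\Sigma$ be its finite set of poles on $Y(M)$, and suppose that $\Sigma$ contains a point, given by a curve $A$ with level structure. Let $\ell\in\mc P$, and let $C\subset A$ be a subgroup of order $\ell$. The $T_\ell$-neighbours of $A/C$ are $A$ itself and the quotients of $A$ by the cyclic subgroups of order $\ell^2$ containing $C$. The number of isogenies of degree $\ell$ or $\ell^2$ between two given complex elliptic curves is bounded independently of $\ell$. So for large $\ell$, one of the $\ell+1$ subgroups $C$ has the property that $A/C\notin\Sigma$ and that exactly one of its neighbours, counted with multiplicity, lies in $\Sigma$. Then $T_\ell f_\mu$ has a pole at $A/C$ while $f_\mu$ does not, contradicting Lemma~\ref{lem:eigen}. There is no pole at a cusp, since $T_\ell$ would multiply its order by $\ell$. The constant terms vanish because $1+\ell^c\ne\pi^c+\ol\pi^c$.

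It follows that $f_\mu(M\tau)$ is a linear combination of forms $g(d\tau)$, where each $g$ is a newform of weight $c+1$ whose Hecke polynomial at every $\ell\in\mc P$ has roots $\pi^c$ and $\ol\pi^c$. Let $\chi$ be a Hecke character of $K$ with $\chi((\alpha))=\alpha^c$ for $\alpha\equiv1\pmod M$. By Chebotarev's theorem, the Galois representations attached to $g$ and to the theta series of $\chi$ have the same trace on $G_{K_M}$. They are semisimple, so the former is abelian on $G_{K_M}$. By Ribet \cite[Proposition~4.4 and Theorem~4.5]{Ri}, a newform of weight at least two whose representation is abelian on an open subgroup is attached to a Hecke character of an imaginary quadratic field $K'$. Choosing an $\ell\in\mc P$ that splits in $K'$, we see that a positive power of $\pi$ lies in $K'$. No such power is rational, so $K'=K$.

Thus $|a_n(g)|$ is at most $n^{c/2}$ times the number of ideals of $\OO_K$ of norm $n$. As $p$ does not split, this number does not change when $n$ is multiplied by $p^2$.
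\end{proof}

\subsection{Proof of Theorem~\ref{thm:vanishing}}
Let $c\ge1$, and let $v$ lie above a prime $p$ that does not split in $K$. Choose a non-zero $x_0\in V_v\cap\End(E_v)$. If $p\ne3$, we require that $3\nmid\deg x_0$. This is possible because $\End(E_v)\otimes\ZZ_3$ is the full endomorphism ring of the Tate module $T_3E\cong\OO_K\otimes\ZZ_3$, on which conjugation is an antilinear automorphism. Choose $N$ as in Lemma~\ref{lem:separate}, divisible by $3$ if $p\ne3$. Then choose $Q$ and $L$ as in \S\ref{sec:theta}, and include $v$ among the places over which we sum.

Since $Q$ generates $E[N]$, there is $y_0\in\OO_K$ with $y_0Q=-x_0Q$. Let $r\ge1$ satisfy $p^r\equiv1\pmod N$, and also $p^r\equiv1\pmod{3N}$ if $p\ne3$. Then $y_0+p^rx_0$ kills $Q$, so
\[ y_0+p^rx_0=\vp_r\circ u,\qquad N\deg\vp_r=\deg y_0+p^{2r}\deg x_0. \]
We can choose $y_0$ so that $3\nmid\deg\vp_r$ for all these $r$. If $p=3$, take $y_0\equiv1\pmod3$. If $p\ne3$, then $\deg\vp_r$ modulo $3$ is independent of $r$, and $\deg y_0\equiv-\deg x_0\not\equiv0\pmod3$. Replacing $y_0$ by $(1+N)y_0$ changes $\deg\vp_r$ by $(2+N)\deg y_0\not\equiv0\pmod3$, so one of these two choices works.

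Let $\mu$ be the class of $y_0$. The endomorphism $y_0$ lifts to $\mc E$, and $u$ has degree prime to $p$. So $\omega_v(\mu,p^rx_0)=\nu_v(\vp_r)$ is the largest $a$ such that $p^rx_0$ lifts modulo $\mathfrak m_v^a$. By Drinfeld's rigidity lemma \cite[Lemma~1.1.3]{Ktz}, for each $a$ some $p$-power multiple of $x_0$ does so. Hence
\begin{equation}\label{eq:unbounded}
\omega_v(\mu,p^rx_0)\longrightarrow\infty.
\end{equation}

Now let $(v',x)$ be any pair with $\deg x=p^{2r}\deg x_0$ and $\omega_{v'}(\mu,x)\ne0$. The quaternion algebras $K\oplus Kx$ and $K\oplus Kx_0$ are isomorphic, so $v'$ lies above $p$. The element $y_0+x$ is an endomorphism of $E_{v'}$ that kills $Q$. So $x$ is an endomorphism with $xQ=x_0Q$, and by antilinearity it agrees with $x_0$ on $E[N]$. The ring $\End(E_{v'})\otimes\ZZ_p$ is the maximal order of a division algebra, so it contains every element of integral degree. Hence $p^{-r}x$ is also an endomorphism. By Lemma~\ref{lem:separate}, the pair $(v',p^{-r}x)$ is conjugate to $(v,x_0)$ under $G_F$.

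Take $\lambda$ to be invariant under $\Gal(L/F)$. Then
\[ b_\mu(p^{2r}\deg x_0)=p^{rc}\,\lambda\big([x_0^{[c]}]_v\big)\sum_{(v',x)}\omega_{v'}(\mu,x). \]
The terms of the last sum are non-negative, so it tends to infinity by \eqref{eq:unbounded}. Proposition~\ref{prop:growth} forces $\lambda([x_0^{[c]}]_v)=0$. This holds for every invariant $\lambda$, so $\Tr[x_0^{[c]}]_v=0$. Lemma~\ref{lem:reduction} completes the proof.\qed

\section{Beilinson's conjecture and the $\ell$-adic regulator}\label{sec:main}

\subsection{Surjectivity of the boundary map}

\begin{theorem}\label{thm:main}
Let $E$ be an elliptic curve with CM by $K$ that satisfies Hypothesis~\ref{hyp}. Let $F\subset\Omega$ be a number field, and let $X/F$ be a smooth projective variety. Suppose that the rational Chow motive of $X_\Omega$ is a direct summand of a finite sum of Tate twists of motives of powers of $E$. Then, for every smooth projective model $\mc X$ of $X$ over a non-empty open subset of $\Spec\OO_F$ and every $i$, the map $\partial$ in \eqref{eq:loc} is surjective and
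\[ \CH^{i+1}(\mc X)\xrightarrow{\ \sim\ }\CH^{i+1}(X). \]
\end{theorem}
\begin{proof}
We must show that vertical classes on $\mc X$ vanish. After an isogeny, we may assume that $\End(E)=\OO_K$. Pull-back to a finite extension is injective on Chow groups and preserves vertical classes. We may therefore enlarge $F$ inside $\Omega$ so that $K\subset F$, the curve $E$ is defined over $F$, and the diagonal of $X$ is rationally equivalent to $\sum_j\beta_j\circ\alpha_j$. Here $\alpha_j$ is a correspondence over $F$ from $X$ to some $E^{m_j}$, and $\beta_j$ is one in the opposite direction.

Choose $L$ as in Section~\ref{sec:CM}, and extend the $\alpha_j$ and $\beta_j$ to the models over $L$ by taking closures. These extensions are Galois-invariant. Specialisation respects rational equivalence and composition of correspondences \cite[\S20.3]{Fu}, so $\sum\beta_j\circ\alpha_j$ acts as the identity on the Chow groups of each closed fibre. If $\xi$ is the pull-back of a vertical class on $\mc X$, it follows that $\xi=\sum\beta_{j*}\alpha_{j*}\xi$. Each $\alpha_{j*}\xi$ is the restriction of a Galois-invariant vertical class on $\mc E^{m_j}$, so it vanishes by Theorem~\ref{thm:vanishing}.
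\end{proof}

\begin{corollary}
The map $\partial$ is surjective in every codimension for the following varieties over $\QQ$:
\begin{enumerate}
\item every power of an elliptic curve over $\QQ$ with complex multiplication;
\item the Fermat hypersurfaces $x_0^d+\dots+x_{m+1}^d=0$ with $d=3$ or $4$, for every $m\geq1$.
\end{enumerate}
\end{corollary}
\begin{proof}
The first case follows from Lemma~\ref{lem:hyp}. In the second, write $X_m$ for the hypersurface, and take $K=\QQ(\mu_d)$. The field $\QQ(\mu_{2d})$ lies in $\Omega$, because an element of $\widehat\ZZ^\times$, viewed as an idele of $K$, acts on roots of unity through a square. Over this field, $X_0$ consists of rational points, and for $m\geq2$ the blow-up of $X_{m-1}\times X_1$ along $X_{m-2}\times X_0$ maps onto $X_m$ \cite[\S1]{SK}. By induction, the motive of $X_m$ is a summand of a sum of Tate twists of motives of powers of the curve $X_1$.

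For $d=3$, this curve is an elliptic curve over $\QQ$ with CM by $K$. For $d=4$, its quotients by the three involutions $x_i\mapsto-x_i$ are all isomorphic to the curve $w^2+x^4+y^4=0$. They show that the Jacobian of $X_1$ is isogenous to the cube of an elliptic curve over $\QQ$ with CM by $K$. In both cases Theorem~\ref{thm:main} applies.
\end{proof}

\begin{remark}
Our argument shows that vertical cycles are torsion, but gives no bound on their orders. It does not treat arbitrary number fields $F$, because Lemma~\ref{lem:separate} cannot distinguish places that are conjugate over $\Omega$. Theorem~\ref{thm:modular} holds without complex multiplication, but we do not know how to deduce vanishing from it in that case.
\end{remark}

\subsection{A conjecture of Bloch--Kato}
Let $E/\QQ$ have CM by $K$, and put $X=E^m$ and $V=H^{2i}(X_{\ol\QQ},\QQ_\ell(i+1))$. Let $H^1_g(\QQ,V)$ be the group of classes that are unramified at almost all primes and de Rham at $\ell$. The $\ell$-adic regulator on $\CH^{i+1}(X,1)$ takes values in this group, the condition at $\ell$ being \cite[Theorem~B]{NN}. Bloch and Kato \cite[Conjecture~5.3]{BK} predict that it becomes an isomorphism after tensoring with $\QQ_\ell$.

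\begin{theorem}
If $\ell$ splits in $K$, then $\CH^{i+1}(E^m,1)\otimes\QQ_\ell\to H^1_g(\QQ,V)$ is surjective for all $m$ and $i$.
\end{theorem}
\begin{proof}
The K\"unneth formula and the decomposition of the symmetric powers of a CM form (see \cite[Proposition~3.1]{HL}) give $V=V_0\oplus V_1$. Here $V_0(-1)$ is spanned by classes of cycles defined over $K$, and $V_1(-1)$ is a sum of representations induced from the characters $(\psi/\ol\psi)^c$ of $G_K$ with $c\ge1$. By Kummer theory, $H^1_g(\QQ,V_0)$ is spanned by the regulators of norms of products of these cycles with elements of $K^\times$. It remains to treat $V_1$.

Each summand of $V_1$ is the cohomological representation of a newform of weight $2c+1$, twisted by $c+1$. This twist is critical and not central. Kato \cite[Theorem~14.2]{Ka} proved that the Bloch--Kato Selmer group is finite at every such twist, so $H^1_f(\QQ,V_1)=0$. Since $\ell$ splits in $K$, the Frobenius slopes of $D_{\rm cris}(V_1^*(1))$ are non-zero. Hence $H^1_g(\QQ_\ell,V_1)=H^1_f(\QQ_\ell,V_1)$ by \cite[\S3.8]{BK}. For $p\ne\ell$, inertia acts on $V$ through a finite group, so the residue maps give an injection
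\[ H^1_g(\QQ,V_1)\hookrightarrow\bigoplus_{p\ne\ell}V_1(-1)^{G_{\QQ_p}}. \]

Choose a finite Galois extension $L/\QQ$ containing $K$ over which $E$ has good reduction everywhere. By Theorem~\ref{thm:finite}, the space $V(-1)^{G_{\QQ_p}}$ is spanned by the classes of the $\Gal(L/\QQ)$-invariant elements of $\bigoplus_{\mathfrak p\mid p}\CH^i(\mc E^m_{\mathfrak p})$. Apply Theorem~\ref{thm:vanishing} with $F=K$, after an isogeny if necessary. It shows that each such element is the boundary of a class in $\CH^{i+1}(X_L,1)$ which has no boundary at any other prime. By averaging, we may take this class to come from $X$. The regulator carries boundaries to residues at the primes different from $\ell$. So the $V_1$-components of regulators surject onto the direct sum above, and therefore span $H^1_g(\QQ,V_1)$.
\end{proof}

\end{document}
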